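\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}

\title{Finite presentability of the groups of flow equivalences of topological Markov shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the one-sided flow equivalences of an irreducible one-sided topological Markov shift onto itself form a finitely presented group. We also prove that the mapping class group of the two-sided shift is finitely presented. It follows that the automorphism group and the outer automorphism group of Thompson's group $V$, and of every Higman--Thompson group, are finitely presented, and so is the Weyl group of every simple Cuntz--Krieger algebra. The proof uses the finiteness of $K_2(\Z)$ and $K_3(\Z)$.
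\end{abstract}

2020 {\it Mathematics Subject Classification}:
Primary 37B10; Secondary 20F05, 20F28, 46L55.

\section{Introduction}

The classification of topological Markov shifts up to flow equivalence is among the most complete results of symbolic dynamics. Let $A$ be an irreducible $N\times N$ matrix over $\{0,1\}$ which is not a permutation matrix, and let $(\bar X_A,\bar\sigma_A)$ and $(X_A,\sigma_A)$ be its two-sided and one-sided shifts. The flow equivalence class of the former is determined by the group $\Z^N/(I-A)\Z^N$ and the number $\det(I-A)$ (\cite{PS}, \cite{BF}, \cite{Fr}). For one-sided shifts the corresponding notion is continuous orbit equivalence \cite{Ma1}. This is a homeomorphism $h:X_A\to X_B$ such that
\[
\sigma_B^{k(x)}(h(\sigma_A(x)))=\sigma_B^{l(x)}(h(x)),\qquad x\in X_A,
\]
for continuous nonnegative integer valued functions $k,l$, and such that $h^{-1}$ has the same property. It was classified by Matsumoto and Matui \cite{MM}. Matsumoto \cite{Ma3} then defined one-sided flow equivalence by means of suspensions, and showed that $h$ implements one exactly when it is a continuous orbit equivalence.

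These theorems decide whether an equivalence exists. To describe all equivalences, one has to understand two groups. The first is the group $\mathcal N_A$ of homeomorphisms of $X_A$ which implement a one-sided flow equivalence of $(X_A,\sigma_A)$ with itself. The second is the mapping class group $\M_A$, which consists of the isotopy classes of flow equivalences of $(\bar X_A,\bar\sigma_A)$ with itself.

Both groups are large. Boyle and Chuysurichay \cite{BC} showed that $\M_A$ contains $\Aut(\bar\sigma_B)/\langle\bar\sigma_B\rangle$ for every shift $\bar\sigma_B$ flow equivalent to $\bar\sigma_A$, has solvable word problem and is not residually finite. They raised the problem of finite generation. The group $\mathcal N_A$ is the automorphism group of the continuous full group $\Gamma_A$ (\cite{Ma1}, \cite{Ma2}, \cite{Mt}), which is Thompson's group $V$ for the full $2$-shift. The automorphisms of Thompson's groups $F$ and $T$ were determined by Brin \cite{Br}. Those of $V$ were described as transducers in \cite{BCMNO}, and $\Out(\Gamma_A)$ was recently shown to be $C^*$-simple \cite{BLT}. The group $\mathcal N_A$ is also the Weyl group of the Cuntz--Krieger algebra $\mathcal O_A$, that is, the group of automorphisms preserving the diagonal $\mathcal D_A$ modulo those fixing it pointwise. Its study goes back to Cuntz \cite{Cu} (cf.\ \cite{CHS}). Although $\Gamma_A$ is known to be finitely presented \cite{Mt}, we know of no such result in the literature for $\mathcal N_A$ or $\M_A$, for any $A$. Our main result is the following.

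\begin{theorem}[{Theorem \ref{thm:main}}]
The groups $\mathcal N_A$ and $\M_A$ are finitely presented.
\end{theorem}

\begin{corollary}[{Corollary \ref{cor:main}}]
The groups $\Aut(\Gamma_A)$ and $\Out(\Gamma_A)$ and the Weyl group of $\mathcal O_A$ are finitely presented. In particular $\Aut(V_{n,r})$ and $\Out(V_{n,r})$ are finitely presented for all Higman--Thompson groups $V_{n,r}$.
\end{corollary}

In Section 2 we present flow equivalences by moves on graphs. This presentation is infinite, because the graphs have arbitrarily many edges and vertices. In Section 3 we attach a finitely presented group to each graph with many parallel edges, and prove that the moves do not change this group. Modulo this group only the matrices of the graphs remain. In Section 4 we compare them with Volodin's model of algebraic $K$-theory. Section 5 passes from arbitrary graphs to graphs with many parallel edges, for flow equivalences which leave a certain subgraph untouched. Section 6 removes this restriction.

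Several tools are borrowed. Section 2 adapts Wagoner's method of Markov partitions \cite{Wa}. The row and column operations are those of Franks \cite{Fr} and Boyle \cite{Bo}, and our swaps are a form of the marker method \cite{BLR}. Lemma \ref{lem:prefix} follows Brown's treatment of Thompson's groups (\cite{B3}, \cite{St}). The spheres in Section 4 are analogues of the relations among three handle slides in \cite{HW}.

Throughout the paper, $\N$ is the set of positive integers. Infinite invertible matrices and permutations of $\N$ differ from the identity in finitely many places.

\section{Flow equivalences of graphs with boundary}

A graph is finite and directed, and may have loops and parallel edges. We write $E(i,j)$ for the set of edges from $i$ to $j$. The vertices other than sources and sinks are {\it interior}, and they span the {\it core}. A graph is {\it admissible} if its core is strongly connected and is not a cycle, and each source and each sink is adjacent to the core. We put
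\[
M_G(i,j)=|E(i,j)|-\delta_{ij},
\]
where the row index $i$ is not a sink and the column index $j$ is not a source.

A maximal path may be finite, one-sided infinite or bi-infinite, and is considered up to shift. Let $\Sigma_G$ be the compact space of maximal paths with a marked point, each edge being a unit interval. A {\it flow equivalence} $G\to G'$ is a homeomorphism $\Sigma_G\to\Sigma_{G'}$ which preserves the direction of each path and the names of its source and sink. We identify two of them if they act in the same way on maximal paths. This defines a groupoid $\G$ on the admissible graphs, with vertex groups $\M(G)$. If $G$ is the graph of $A$, then $\M(G)=\M_A$ by \cite[Theorem 6.2]{BCE}.

We regard a path as being cut at each visit to a vertex. Let $e\in E(i,j)$ with $i\ne j$. If $j$ is interior, the {\it row operation} at $e$ erases the cut after every occurrence of $e$. It replaces $e$ by new edges $ef$, one for each edge $f$ leaving $j$, and adds row $j$ of $M_G$ to row $i$. If $i$ is interior, the {\it column operation} at $e$ erases the cut before $e$, and adds column $i$ to column $j$. Operations at edges leaving a source or entering a sink are {\it boundary operations}. The graphs obtained from $G$ by boundary operations are its {\it expansions}, and they form a directed set. The {\it elimination} $G\to G/w$ of an interior vertex $w$ without loops erases all cuts at $w$. These moves, and the state splittings of \cite{LM}, are flow equivalences.

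\begin{lemma}\label{lem:ends}
Let $G,G'$ be admissible graphs with the same core. A flow equivalence $g:G\to G'$ which fixes every bi-infinite path is induced by an isomorphism, identical on the core, between expansions of $G$ and $G'$.
\end{lemma}
\begin{proof}
By \cite[Theorems 3.1 and 6.2]{BCE}, $g$ moves each point of the suspension of the core along its path by a continuous amount. A point far from the ends of its path is close to this suspension. By uniform continuity, $g$ therefore reproduces edge by edge the part of each maximal path which lies beyond a fixed distance from its ends. The initial segment is replaced by a word which depends continuously on the path, hence on a fixed number of initial edges. The same holds for the final segment. Expand $G$ along all sufficiently long initial and final segments, and expand $G'$ along their images. The finitely many paths not covered by this rule become edges from sources to sinks, and $g$ matches them.
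\end{proof}

\begin{proposition}\label{prop:pres}
The groupoid $\G$ is generated by graph isomorphisms, eliminations and boundary operations, subject to the following relations. Isomorphisms compose as usual and commute with the other generators. Two of the other generators with the same domain commute, provided that no cycle loses all its cuts. The same holds for the full subgroupoid of graphs with at least three interior vertices.
\end{proposition}
Here commutation means that the two sets of cuts may be erased in either order. In particular the elimination of $w$ absorbs a boundary operation at an edge incident to $w$.
\begin{proof}
Let $\mathcal P$ be the groupoid so presented. We construct an inverse to $\mathcal P\to\G$, at first for graphs without sources and sinks. All partitions below can be taken as fine as we like, which gives the last assertion.

An out-splitting $G\to G'$ defines a graph with two layers of vertices, in which each vertex of $G$ is followed by its descendants. Eliminating either layer gives a morphism $G\to G'$ of $\mathcal P$. If two out-splittings compose to an out-splitting, a graph with three layers shows that their morphisms compose. In particular a trivial splitting gives the identity. The same holds for in-splittings. An in-splitting $G^{\rm in}$ and an out-splitting $G^{\rm out}$ of $G$ commute in $\mathcal P$. Indeed, form the three-layer graph $G^{\rm in},G,G^{\rm out}$, and the one which has the double splitting in the middle. They become equal when the middle layer is eliminated.

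Now consider the partitions which present a given shift as a vertex shift. (A graph is joined to its partition by edges through the complete out-splitting.) They are directed by refinement. For an interval $I\ni0$ put $P^I=\bigvee_{i\in I}\sigma^{-i}P$. If $Q$ refines $P$, then $P^I=P^I\vee Q$ for large $I$, and this partition is reached by splittings from both $P$ and $Q$. This defines a morphism $P\to Q$, which agrees with the previous one for a splitting. If $R$ refines $Q$, the families $P^I\vee Q^J$ and $P^I\vee Q^J\vee R$ are commutative diagrams of splittings, which coincide as soon as $I$ or $J$ is large. Hence $P\to Q\to R$ equals $P\to R$. Thus a shift determines an object of $\mathcal P$ up to canonical isomorphism, functorially for conjugacies.

Let $C'$ be a clopen subset of a shift $C$ which meets every orbit. Choose a partition for which $C'$ is a union of atoms, and eliminate the other atoms. The resulting morphism $C\to C'$ is independent of the partition, as one sees by making the eliminations in both layers of a splitting. These morphisms are transitive.

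Call a cross section of the suspension of $C$ flat if it is a finite union of sets $U\times\{t\}$ with $U$ clopen. Flat cross sections are directed under union, so that their objects are canonically identified. By the Parry--Sullivan theorem \cite[Theorem 4.1]{BCE}, every flow equivalence has a representative preserving flatness, and such a representative defines a morphism of $\mathcal P$. Suppose that it fixes every orbit. Then it flows each point for a continuous time $\beta$, which is locally constant on $C$. Flowing for time $u\beta$, $0\le u\le1$, gives flat cross sections $C_u$ conjugate to $C$ \cite[Theorem 3.1]{BCE}. For $u'$ near $u$, both $C_u$ and $C_{u'}$ alternate with a small forward translate of $C_u$. The two unions are the two-layer graphs of trivial splittings. So the morphism is the identity, and the inverse functor is well defined.

Finally allow sources and sinks. For a core $G_0$, let $\mathcal T(G_0)\subset\mathcal P$ be generated by the boundary operations and the isomorphisms fixing $G_0$. Each of its elements is an isomorphism between two expansions. If it acts trivially on the aperiodic one-sided paths, the expansions are equal. Hence $\mathcal T(G_0)$ embeds in $\G$, and Lemma \ref{lem:ends} describes its image. An elimination therefore induces a fully faithful functor $\mathcal T(G_0)\to\mathcal T(G_0/w)$, which is onto on objects. The generators and relations for cores lift to $\mathcal P$. It follows that $\mathcal P\to\G$ is full, and that a morphism which is trivial on the core lies in $\mathcal T(G_0)$. This completes the proof.
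\end{proof}

\begin{proposition}\label{prop:onesided}
Add to the graph of $A$ a source with one edge to each vertex. The resulting graph $G$ satisfies $\M(G)\cong\mathcal N_A$.
\end{proposition}
\begin{proof}
The maximal paths from the source form $X_A$. A homeomorphism is a continuous orbit equivalence exactly when it and its inverse carry local prefix replacements to local prefix replacements. The generators of $\G$ have this property, so restriction gives a homomorphism $\M(G)\to\mathcal N_A$. An element of its kernel fixes all periodic orbits, and is trivial by \cite[Theorem 3.1]{BC}.

Let $h\in\mathcal N_A$. By \cite[Proposition 3.2 and Theorem 4.1]{CEOR} and their proofs, some flow equivalence of the core acts as $h$ on right tails. Lift it to $g:G\to G'$, where $G'$ has the same core. Then $gh^{-1}$ preserves the tail of each path. By Baire's theorem it is a prefix replacement on some open set. The set of points near which this holds is open and invariant under tail equivalence, so it is everything. By compactness, $gh^{-1}$ is an isomorphism between expansions. Thus $h$ comes from $\M(G)$.
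\end{proof}

We will use the following criterion twice.

\begin{lemma}\label{lem:sc}
Let $\mathcal S$ be a nonempty simplicial complex. Suppose that for any simplices $\sigma_1,\dots,\sigma_m$ there are distinct new vertices $x_1,\dots,x_m$ such that $\tau\cup\{x_i\mid i\in I\}$ is a simplex whenever $I\neq\emptyset$ and $\tau\subset\bigcap_{i\in I}\sigma_i$, possibly with $\tau=\emptyset$. Then $\mathcal S$ and its complex of ordered simplices are simply connected.
\end{lemma}
\begin{proof}
The case $m=2$ gives connectedness. A loop with edges $\sigma_1,\dots,\sigma_{m-1}$ is homotopic to the loop through $x_1,\dots,x_{m-1}$, which is coned off by $x_m$.
\end{proof}

\section{Groups generated by swaps}

Two paths are {\it parallel} if they have the same endpoints. A set of nonempty paths is {\it non-overlapping} if two different occurrences of its members never share an edge. For a non-overlapping pair of parallel paths $u,v$, the {\it swap} $(u\;v)\in\M(G)$ exchanges all occurrences of $u$ and $v$. For distinct loops $a,b$ at one vertex, $t^+(a,b)$ exchanges $a$ and $b$ wherever they are followed by $a$ or $b$, and $t^-(a,b)$ does so wherever they are preceded by $a$ or $b$. The involutions
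\[
(a\;b),\qquad(ab\;c),\qquad t^\pm(a,b),
\]
for distinct edges $a,b,c$, are called {\it basic}, and these edges are their {\it letters}.

For a set $B$ of edges, a {\it $B$-run} of a path is a maximal subpath, possibly empty, with edges in $B$. A {\it prefix replacement} is a permutation $\pi$ of a set of finite paths, preserving endpoints, such that $\pi(xy)=\pi(x)y$ for all long $x$. Suffix replacements are defined in the same way. A basic element $\omega$ with letters in $B$ acts on each $B$-run separately, and
\begin{equation}\label{eq:pi}
\omega(bx)=\pi_\omega(b\,\omega(x))\qquad\text{for every edge }b.
\end{equation}
Here $\pi_\omega$ exchanges the prefixes $u,v$ if $\omega=(u\;v)$. If $\omega=t^\pm(a,b)$, it applies $\omega$ to the first two letters. For $g\notin B$ we write $\pi_\omega^g$ for the product of one or two swaps which applies $\pi_\omega$ after each $g$.

We fix constants $r_0\ll r\ll K$ in this order. {\it Bounded} always means bounded by an absolute constant, and a {\it bounded element} is a product of boundedly many basic elements. The constant $r_0$ is absolute, and $r$ exceeds the finitely many absolute bounds which occur below. A graph is {\it thick} if it has at least two interior vertices and $|E(i,j)|\ge K$ for every row $i$ and column $j$.

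In a thick graph, a word of length at most $r$ in basic elements is trivial in $\M(G)$ exactly when it fixes every finite path in its letters. Basic elements also act on strings of letters which are not paths, and respect their decomposition into paths. Hence triviality depends only on the letters of the word, and not on the graph.

\begin{lemma}\label{lem:compress}
In a thick graph, a swap of paths of bounded length is a bounded element.
\end{lemma}
\begin{proof}
Suppose $|u|\ge2$. Let $b$ be the first letter of $u$ which is not an initial letter of $u$ or $v$, and let $a$ be the letter before it. Since the pair is non-overlapping, $b$ exists and $a$ is not a final letter of $u$ or $v$. So no occurrence of $ab$ crosses an end of $u$ or $v$. Conjugation by $(ab\;c)$, with $c$ a new edge, turns $(u\;v)$ into a shorter swap. We conclude by induction.
\end{proof}

\begin{definition}
For a thick graph $G$, the group $H(G)$ is generated by the basic elements, subject to the following relations.
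\begin{enumerate}
\item[(U)] All relations of length at most $r$ which hold in $\M(G)$.
\item[(F)] For distinct parallel edges $a,b$,
\[
(a\;b)=t^+(a,b)\prod_{f\ne a,b}(af\;bf),\qquad
(a\;b)=t^-(a,b)\prod_{g\ne a,b}(ga\;gb).
\]
\end{enumerate}
In (F) the factors $t^\pm$ are omitted unless $a,b$ are loops. The first relation is omitted if $a$ ends at a sink, and the second if $a$ starts at a source.
\end{definition}

By (U), each bounded element has a well defined lift to $H(G)$, which we denote by the same symbol. This gives (F) its meaning. The group $H(G)$ is finitely presented, and the group of permutations of parallel edges lifts to it. A move makes relations longer, so it is not evident that it preserves (U). The next two lemmas deal with this.

\begin{lemma}\label{lem:prefix}
On a finite vertex set, let $B$ be a finite set of edges, and let $D$ be a disjoint set with infinitely many edges for each pair of endpoints. Let $P$ be the group of prefix replacements of the paths $du$, with $d\in D$ and $u$ a path in $B$, which are trivial for almost all $d$. Then $P$ is generated by the elements $(d\;d')$ and $(db\;d')$, where $d,d'\in D$ and $b\in B$. It is presented by their relations of length at most $r_0$.
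\end{lemma}
\begin{proof}
The standard cone at $d$ is the set of paths $du$. A cone is the image of a standard cone under an element of $P$, together with its parametrization. A basis is a partition of the paths into finitely many points and into cones, almost all standard. Expanding a cone replaces it by its root, as a point, and by one cone for each $b\in B$ which can follow. Any two bases have a common expansion. So the cube complex whose cubes are simultaneous expansions of different cones is contractible (\cite{St}, \cite{B3}). For the same reason, two bases lie in one $P$-orbit if they have equally many points with each pair of endpoints.

Filter the complex by the number $m$ of points. A simplex in a descending link chooses some points, and disjoint families of cones to merge with them. As the supply of cones is infinite, the link is simply connected for $m\ge3$. Hence the subcomplex $m\le2$ is simply connected. Its orbits of cells are represented, uniquely up to permutations of $D$, by the faces of the squares at the standard basis. By \cite{B1}, $P$ is generated by the stabilizers $P_F$ of the expansions at sets $F\subset D$ with $|F|\le2$. The further relations identify $P_F$ and $P_{F'}$ along their intersection for $F\subset F'$, and describe conjugation by permutations of $D$.

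The group $P_F$ permutes the cones and the points of its basis. The transpositions of cones are bounded words in our generators, and their defining relations are bounded. Points can be exchanged only if $F=\{d,d'\}$ is a parallel pair, namely by $(d\;d')\prod_b(db\;d'b)$. This is an involution commuting with each transposition of cones. Both facts follow from bounded relations, because the factors commute with each other, and all but boundedly many commute with the transposition. The identifications and conjugation relations follow in the same way.
\end{proof}

\begin{lemma}\label{lem:twist}
Map the basic elements of a thick graph $G$ to a group so that all their relations of length at most $r_0$ hold. Let $\omega_1,\dots,\omega_m$, $m\le r$, be basic elements with set of letters $B$. Let $c_1,\dots,c_m$ be bounded words in the elements $(d\;d')$, $(db\;d')$ with $b\in B$ and $d,d'\notin B$. If both $\omega_1\cdots\omega_m$ and $c_1\omega_1\cdots c_m\omega_m$ are trivial in $\M(G)$, they have the same image.
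\end{lemma}
\begin{proof}
Each $\omega=\omega_k$ commutes with $(d\;d')$, and \eqref{eq:pi} gives $\omega\,(db\;d')\,\omega=\pi_\omega^d\,(db\;d')\,\pi_\omega^d$. Also $\pi_\omega^d$ is a bounded word of the same kind as the $c_k$. We take $r_0$ large enough to include these relations. They rewrite the second word as $c\,\omega_1\cdots\omega_m$, where $c$ is a relator of the group $P$ in Lemma \ref{lem:prefix}. For given $r$ there are finitely many such $c$ up to renaming, and each is derived using finitely many edges of $D$. We take $K$ so large that these edges are available.
\end{proof}

Let $B$ be a bounded set of edges, and divide the other edges into classes of at most two edges. An element of $H(G)$ is {\it right regular} if it has the form $\omega\prod_hx_h$. Here $\omega$ is a bounded word with letters in $B$, and $h$ runs over the classes. Each $x_h$ is a bounded element which acts by one suffix replacement on the words $uf$, where $f\in h$ and $u$ is the $B$-run before $f$, and changes nothing else. The $x_h$ commute for different $h$, and their form is preserved under conjugation by basic elements with letters in $B$. So, for a fixed division into classes, a bounded product of right regular elements is right regular for a larger $B$. {\it Left regular} elements are defined symmetrically, and the next lemma has a symmetric version.

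\begin{lemma}\label{lem:regular}
\textup{(i)} Let $u,v$ be parallel paths in $B$ of bounded length, neither a suffix of the other. Then $\prod_{f\notin B}(uf\;vf)$ is a bounded element of $H(G)$.

\textup{(ii)} A right regular element which is trivial in $\M(G)$ is trivial in $H(G)$.
\end{lemma}
\begin{proof}
(i) Denote the product by $[u,v]$. We may enlarge $B$ by boundedly many edges. If $u,v$ are edges, the assertion is (F). Conjugation by $(ab\;d)$ turns $[d,c]$ into $[ab,c]$, when $a,b,c,d$ are distinct. Every $[u,v]$ is a bounded product of elements of these two kinds, as one sees for each $f$ separately.

(ii) Triviality implies that $x_h(uf)=\omega^{-1}(u)f$. Thus $\omega^{-1}$ is a suffix replacement on the paths in $B$ ending at any given interior vertex. Apply the reversed form of Lemma \ref{lem:prefix}, with $D$ consisting of the possible last letters and of new edges. It shows that this replacement is a product of exchanges of suffixes. The product is bounded, since there are finitely many possibilities for $B$ and $\omega$ up to renaming. By (i), $\prod_hx_h$ is a bounded element, and (U) applies.
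\end{proof}

\begin{proposition}\label{prop:iso}
Let $G\to G'$ be a row operation or an in-splitting of one vertex into two, where $G,G'$ are thick. Then there is an isomorphism $\varphi:H(G')\to H(G)$ compatible with $\M(G')\cong\M(G)$. It takes basic elements to left regular elements, and to bounded elements in the case of an operation. The symmetric statement holds for column operations.
\end{proposition}
\begin{proof}
For an operation at $e\in E(i,j)$, put $E^*=\{e\}$, and write $f^*$ for the new edge $ef$. For a splitting of $j$ into $j,j^*$, let $E^*$ be the set of edges redirected to $j^*$, and let $f^*$ be the copy of $f$ leaving $j^*$. We call $f,f^*$ twins.

A set of edges of $G'$ is {\it generic} if it contains no edge $ef$ in the first case, and no pair of twins in the second. Any $3r$ edges can be made generic by permuting parallel edges. A basic element $\omega$ of $G'$ with generic letters has a counterpart $\bar\omega$ in $G$ with the corresponding letters. By \eqref{eq:pi},
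\begin{equation}\label{eq:twist}
\bar\omega=c(\omega)\,\omega .
\end{equation}
Here $c(\omega)=1$ unless $\omega$ starts at $j$ or $j^*$. In that case $c(\omega)$ is the product of swaps obtained from $\pi_\omega$ by replacing the first letters by their twins.

{\it Step 1. Basic elements of $G'$ are left regular in $G$.} It suffices to treat generic ones and the transpositions $(ef\;c)$. The latter are swaps of $G$. For a generic $\omega$ starting at $j$, we have $\omega=\pi^e_\omega\bar\omega$ in the case of an operation. For a splitting, let $\omega$ start at $j$ or $j^*$. Let $E_1$ be the set of edges of $G$ leading to this vertex, and $E_2$ the set of the other edges entering $j$. Then
\begin{equation}\label{eq:left}
\omega=\prod_{g\in E_1}\pi_\omega^g\qquad\text{or}\qquad
\omega=\Big(\prod_{g\in E_2}\pi_\omega^g\Big)\bar\omega ,
\end{equation}
according as the final letters of $\omega$ lie outside or inside $E_1$. As $g$ is never a final letter, each $\pi^g_\omega$ is a product of at most two swaps.

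{\it Step 2. Basic elements of $G$ are right regular in $G'$,} the classes being the pairs of twins. Call a swap or an element $t^\pm$ {\it neutral} if neither of its final letters is in $E^*$, or, for a splitting, if both are. Neutral elements of bounded length are bounded in $G'$. Let $c\in E^*$ and $c'\notin E^*$ be parallel edges which are not loops. Then
\begin{equation}\label{eq:cross}
(c\;c')=\prod_f(cf\;c'f)
\end{equation}
has neutral factors and is right regular in $G'$. Every basic element is a bounded product of neutral elements and such transpositions. Indeed, a transposition of loops is conjugate by neutral swaps to some $(ac\;ac')$, which a transposition \eqref{eq:cross} conjugates to a neutral swap. The other basic elements become neutral after a permutation of their letters.

{\it Step 3. The relations \textup{(U)}.} Steps 1 and 2 and Lemma \ref{lem:regular} define maps $\varphi$ and $\psi$ from the basic elements of $G'$ and $G$ to $H(G)$ and $H(G')$, respectively. By the same lemma they preserve the relations of length at most $r_0$. In particular they respect permutations of parallel edges, and we may check each relation after such a permutation.

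Let $\omega_1\cdots\omega_m$ be a relator in (U) for $G'$ with generic letters. Then $\bar\omega_1\cdots\bar\omega_m$ is a relator in (U) for $G$, and $\varphi(c(\omega_k)\omega_k)=\bar\omega_k$. By Lemma \ref{lem:twist}, $\varphi$ kills the given relator. Conversely, let $\bar\omega_1\cdots\bar\omega_m$ be a relator in (U) for $G$ with no letter in $E^*$. Its image under $\psi$ is $\prod_kc(\omega_k)\omega_k$. By Lemma \ref{lem:twist} this equals $\omega_1\cdots\omega_m=1$.

{\it Step 4. The relations \textup{(F)}.} For $\psi$ we may assume $a,b\notin E^*$. Then the first relator has a right regular image and the second a left regular image, so that both are trivial. For $\varphi$ we may assume that $a,b$ are generic. In the second relation the factors for twins $g,g^*$ combine to $(ga\;gb)$, and the image is left regular. The image of the first relator is right regular, except when $a$ starts at one of the two vertices of a splitting.

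In that case we work in $G$, and let $g,f$ range over edges, counting $a,b$ as a single edge. Let $\theta(g,f)$ exchange $a$ and $b$ wherever they stand between $g$ and $f$. Define $\theta(g,\cdot)$ with no condition on the right. For $g\ne f$, the element $\theta(g,f)$ is a product of at most two swaps. Hence $\theta(g,g)=\theta(g,\cdot)\prod_{f\ne g}\theta(g,f)$ is bounded by Lemma \ref{lem:regular}(i). All these elements commute in $H(G)$. By Lemma \ref{lem:regular}(ii) and its symmetric version, $\theta(g,\cdot)=\prod_f\theta(g,f)$, and $\varphi$ takes the two sides of the relation to $\prod_{g\in E_1}\theta(g,\cdot)$ and $\prod_f\prod_{g\in E_1}\theta(g,f)$. These are equal.

{\it Step 5.} For a basic element $\omega$, the element $\psi\varphi(\omega)$ is right regular in the case of an operation. For a splitting it is left regular, because the factors in \eqref{eq:left} are neutral. So $\psi\varphi$ is the identity. Likewise $\varphi\psi$ fixes the neutral elements, hence by (F) the transpositions \eqref{eq:cross}, hence everything.
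\end{proof}

\section{Thick graphs and algebraic $K$-theory}

Let $G$ be a graph with a distinguished source $t$ and sink $s$. Its {\it closure} $\bar G$ is obtained by adding $K+2$ loops at each of $s,t$, together with $K$ edges from $s$ to $t$ and $K+2$ edges from $t$ to $s$. The added edges contribute the block
\begin{equation}\label{eq:block}
\begin{pmatrix}K+1&K\\K+2&K+1\end{pmatrix},
\end{equation}
of determinant $1$, to $M_{\bar G}$. In this section graphs have $s,t$ as interior vertices, their other interior vertices are elements of $\N$, and their sources and sinks are fixed.

A {\it move} is now one of the following. The first kind is a row or column operation at an edge which neither leaves $s$ nor enters $t$. The second is a {\it stabilization} at two edges $d,d'\in E(t,s)$. It subdivides $d$ into $p:t\to w$ and $q:w\to s$, with $w$ new, and then makes the column operation at $p$ and the row operations at $q$ and $d'$. Moves preserve thickness.

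A stabilization equals the row operation at $d'$, followed by the column operation at $d$ and by the in-splitting of $s$ which separates the edges $gd$. Hence every move $G_1\to G_2$ of thick graphs gives an isomorphism
\begin{equation}\label{eq:transport}
H(G_2)\cong H(G_1),\quad\text{taking basic elements to bounded elements.}
\end{equation}
For a stabilization the boundedness follows from Lemma \ref{lem:regular}(i). Indeed, in terms of $G_1$, each product in \eqref{eq:left} runs over all but boundedly many of the edges entering $s$ or $t$.

Two moves at disjoint sets of edges can be made in either order, unless they are operations of the same type at the two edges of a $2$-cycle. If they are row operations at consecutive edges $e,f$, the two orders are $f,e$ and $e,f,ef$, and symmetrically for columns. We call all these identities {\it squares}.

\begin{lemma}\label{lem:order}
Suppose that some edges of a graph are given row type and some other edges column type, and that no cycle consists of edges of one type. Consider operations of either type at edges composed entirely of edges of that type. Then all maximal sequences of such operations are finite and are equivalent by squares.
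\end{lemma}
\begin{proof}
There are finitely many paths of one type, so the sequences are finite. Two operations available at the same time are at distinct edges and form a square. Newman's lemma applies.
\end{proof}

Let $\F$ be the groupoid on thick graphs generated by the groups $H(G)$, the moves, and the graph isomorphisms which fix all vertices. The relations are as follows. Isomorphisms compose as usual and commute with the other generators. An automorphism equals the corresponding element of $H(G)$. Moves conjugate the groups $H(G)$ by \eqref{eq:transport}. All squares hold. There is an evident functor $\F\to\G$.

Extend each matrix $M_G$ by $-I$ on the unused indices in $\N$. The row operations above generate a group $L$ of infinite matrices. It is an extension of $SL(\Z)$ by a nilpotent group $L_0$, generated by the additions of row $s$ and the additions to row $t$ or to a source row. Define $L'\supset L_0'$ symmetrically for columns. A stabilization changes the extended matrix by an element of $L_0\times L_0'$ depending only on $w$.

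Fix an admissible graph with source $t$ and sink $s$, and let $M$ be the extended matrix of its closure. We restrict $\F$ to the graphs whose matrices lie in the $L\times L'$-orbit of $M$.

\begin{proposition}\label{prop:volodin}
The groupoid $\F$ is connected. The homomorphism from $H(G)$ to the vertex group of $\F$ at $G$ has finite kernel and normal image. The quotient maps onto the stabilizer of $M_G$ in $L\times L'$ with finite kernel.
\end{proposition}
\begin{proof}
The {\it label} of an operation is its type together with the endpoints $(i,j)$ of its edge. The label of a stabilization is $w$. Let $\B$ be the $2$-complex whose vertices are the finite matrices of the graphs in $\F$. At each vertex it has an edge for each label, and a $2$-cell for each square with two different labels.

Choose a graph for each vertex and a move for each edge. Any other choice differs by permutations of parallel edges. A permutation fixing the edges of a move corresponds under \eqref{eq:transport} to the permutation which it induces, by (U). The square for two operations with equal labels follows from (F). Hence the vertex group of $\F$ is obtained from $H(G)\rtimes\pi_1(\B^1)$ by one relation $\partial c=h_c$, with $h_c\in H(G)$, for each $2$-cell $c$. The isomorphisms \eqref{eq:transport} commute around a square, again by (U), so that $\partial c$ acts as conjugation by $h_c$.

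By Whitehead's theorem on free crossed modules \cite{Wh}, $c\mapsto h_c$ extends to a homomorphism $\pi_2(\B,\B^1)\to H(G)$. The kernel in the statement is then the image of $\pi_2(\B)$, and the quotient is $\pi_1(\B)$. Call a sphere in $\B$ {\it liftable} if it is the image of a sphere made of squares of graphs. Liftable spheres have trivial image in $H(G)$. Attach $3$-cells along all of them, and continue to write $\B$.

Let $\tilde\B$ be the regular covering whose vertices are the pairs $(I,g)$, with $I\subset\N$ finite and $g\in L\times L'$, such that $gM$ extends a thick matrix with numbered vertices $I$. Its covering group is the stabilizer of $M$. We must show that $\tilde\B$ is connected and has finite $\pi_1$ and $\pi_2$.

A partial order on $\N$ defines a triangular subgroup of $L$ containing $L_0$, and similarly for $L'$. For a coset $C$ of a product of two such subgroups, let $\B_C$ be the full subcomplex on the vertices with $g\in C$. It is nonempty: as $M(s,t)=K>0$, adding column $t$ and then row $s$ often enough makes any matrix in the orbit thick. Its vertices are partially ordered by sequences of moves. This order is directed, because a nilpotent group is the group of fractions of any submonoid which generates it. We claim that $\B_C$ is $2$-connected.

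Order the rows so that $i<j$ for every row label $(i,j)$ occurring in $\B_C$. List the labels with the stabilizations first, then the row labels lexicographically, and then the column labels in the symmetric way. The squares rewrite two consecutive moves which are out of order. This is the collection process in a nilpotent group. It terminates, and a sorted word is determined by its endpoints. By Brown's theorem on complete rewriting systems \cite{B2}, which applies to categories as well as monoids, the order complex of our poset has a model with these $1$-cells and $2$-cells, and with one $3$-cell for each triple of labels in reversed order. That cell is bounded by the two ways of sorting the triple. A directed poset is contractible, so it suffices to show that these spheres are liftable.

Realize the three labels at distinct edges of one graph. Every operation met in the sorting is then of the kind in Lemma \ref{lem:order}. An operation with row label $(i,j)$ creates new edges of row type only with the later labels $(i,k)$, $k>j$. It creates none of column type. The symmetric statement holds for columns. So, whenever two consecutive moves are out of order, the second is already available before the first, and the rewriting step is a square. The two sorted sequences erase the same cuts. They use the same edges, and differ only in the order of operations with equal labels. These are related by squares which have degenerate image in $\B$. This proves the claim.

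The subcomplexes $\B_C$ cover $\tilde\B$, and they intersect as the cosets $C$ do. By the nerve theorem \cite{Bj}, $\tilde\B$ has the same $\pi_0,\pi_1,\pi_2$ as the nerve of this family of cosets. The nerve is homotopy equivalent to the product of two copies of Volodin's space of $SL(\Z)$. That space is connected, with $\pi_1=K_2(\Z)$ and $\pi_2=K_3(\Z)$ \cite{Su}. Both groups are finite (\cite{Mi}, \cite{LS}).
\end{proof}

We next examine the stabilizer. Let $\mathbf A$ be the group of pairs $(U,U')$ with $UM=MU'$, defined like the stabilizer but with $GL(\Z)$ in place of $SL(\Z)$. Comparing row $s$ and column $t$ on the two sides shows that such a pair adds no multiple of row $s$ or of column $t$. Put $N=-M$, so that $N$ is the identity on the unused indices. The group $SL(\Z)$ on these indices embeds diagonally in $\mathbf A$. Let $\mathbf E$ be its normal closure.

\begin{lemma}\label{lem:algebra}
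The group $\mathbf A/\mathbf E$ is finitely presented, and $H_2(\mathbf E)$ is finitely generated.
\end{lemma}
\begin{proof}
Let $\mathbf D$ consist of the finitely supported integer matrices $h$ on $\N\times\N$ with $\det(1+Nh)=1$. It is a group under $h*h'=h+h'+hNh'$. The homomorphism $h\mapsto(1+Nh,1+hN)$ to $\mathbf A$ has normal image and finitely generated central kernel. Let $I\subset\N$ be a finite set containing the used indices and two others. The subgroups $\mathbf A_I$ and $\mathbf D_I$ supported on $I$ are arithmetic, hence finitely presented \cite{BS}.

Take a disjoint copy of $I$, and let $N_I$ be the block of $N$ on $I$. There are three homomorphisms $\mathbf D_I\to\mathbf D$,
\[
\iota_0(h)=\begin{pmatrix}h&0\\0&0\end{pmatrix},\quad
\iota_1(h)=\begin{pmatrix}h&0\\h&0\end{pmatrix},\quad
\iota_2(h)=\begin{pmatrix}0&0\\h&hN_I\end{pmatrix}.
\]
Conjugation by $\left(\begin{smallmatrix}0&-1\\0&0\end{smallmatrix}\right)\in\mathbf D$ carries $\iota_1$ to $\iota_2$. (This is a form of Vaserstein's identity.) All three take values in the block triangular subgroup $T=W\rtimes(\mathbf D_I\times SL(\Z))$, where $SL(\Z)$ is supported outside $I$ and $W=(\Z^\infty)^I$. Since $W=[SL(\Z),W]$, the normal closure of $SL(\Z)$ contains the images of $\iota_2$, $\iota_1$ and $\iota_0$. Thus $\mathbf D$ maps onto $\mathbf E$.

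The $SL(\Z)$-coinvariants of $W$ and of $\bigwedge^2W$ vanish, and the Steinberg relations give $H_1(SL(\Z);\Z^\infty)=0$. Hence $H_2(T)=H_2(\mathbf D_I\times SL(\Z))$. So $\iota_0$ and $\iota_1$ agree on $H_2$, while $\iota_2$ factors on $H_2$ through $H_2(SL(\Z))=\Z/2$. Therefore $H_2(\mathbf D)$ has order at most $2$, and $H_2(\mathbf E)$ is finitely generated.

The group $\mathbf A_I\cap\mathbf E$ is the image of $\mathbf D_I$, so it remains to show $\mathbf A=\mathbf E\mathbf A_I$. Let $(U,U')\in\mathbf A_{I\cup\{w\}}$ with $w\notin I$, and put $v=U'e_w$. The coordinates of $Nv=Ue_w$ in $\N$ are coprime. Elements of $\mathbf D$ of rank one add, to an unused coordinate of $v$, any combination of the other coordinates of $Nv$ in $\N$. They also add any multiple of an unused coordinate of $v$ to another coordinate. Since $\Z$ has stable rank $2$, we can make the unused coordinates coprime, and then make $v=e_w$. Now row $w$ of $U$ is $e_w^*+\eta$ and row $w$ of $U'$ is $e_w^*+\eta N$, for some row $\eta$. Multiplying by the image of $h=-e_w\eta U^{-1}$ gives an element of $\mathbf A_I$. Induction on the support finishes the proof.
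\end{proof}

Let $\F'$ be obtained from $\F$ by admitting also the graph isomorphisms which rename the vertices in $\N$, with the same relations for isomorphisms.

\begin{proposition}\label{prop:fp}
The vertex groups of $\F'$ are finitely presented.
\end{proposition}
\begin{proof}
The symmetric group $S$ of $\N$ acts on $\F$. Let $\Pi$ be the vertex group of $\F\rtimes S$ at $G$. We obtain $\F'$ by killing, at each graph, the permutations of its unused indices. All their transpositions are conjugate to a single one at $G$. It therefore suffices to show that $\Pi/Q$ is finitely presented, where $Q$ is the normal closure of the alternating group $\mathfrak A$ of all sufficiently large indices.

By Proposition \ref{prop:volodin}, the image $\bar H$ of $H(G)$ in $\Pi$ is finitely presented and normal. The quotient $\Pi/\bar H$ maps with finite kernel onto the stabilizer of $M$ in $(L\times L')\rtimes S$. Multiplying the two matrices by the permutation identifies this stabilizer with a subgroup of finite index in $\mathbf A\times S$. The image of $Q$ is $\mathbf E\times[S,S]$. Indeed it contains $[S,S]$ by taking commutators, hence the copy of $\mathfrak A$ in $\mathbf A$, which normally generates $\mathbf E$.

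The group $Q$ is perfect and centralizes $\bar H$. It has no nontrivial finite quotient, so it also centralizes the finite kernel above. Hence it is a perfect central extension of $\mathbf E\times[S,S]$. By Lemma \ref{lem:algebra} the kernel of this extension is finitely generated, and so is $Q\cap\bar H$. Thus $\Pi/Q$ is built by extensions from $\bar H/(Q\cap\bar H)$, a finite group, and a subgroup of finite index in $\mathbf A/\mathbf E\times\Z/2$. Each of these is finitely presented.
\end{proof}

\section{Flow equivalences and closures}

Every flow equivalence of graphs with a source $t$ and a sink $s$ extends to their closures, by leaving the added edges untouched.

\begin{proposition}\label{prop:factor}
Let $G$ be admissible, with a source $t$ and a sink $s$. Then the homomorphism $\M(G)\to\M(\bar G)$ factors through a finitely presented group.
\end{proposition}
\begin{proof}
We lift the closure functor to a quotient of $\F'$, using Proposition \ref{prop:pres}.

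{\it Step 1. Frames.} In this step graphs need not be admissible. A {\it frame} is a set $R$ of edges leaving $t$ or entering $s$, none of them in $E(t,s)$. It must contain an edge $t\to j$ for each column $j\ne s$ and an edge $i\to s$ for each row $i\ne t$. In $\bar G$, make column operations at the edges of $R$ leaving $t$ and row operations at those entering $s$. This adds column $t$ and row $s$ to all columns and rows outside the block \eqref{eq:block}, and gives a thick graph $\Phi(G,R)$. Three kinds of changes give morphisms of $\F'$.
\begin{enumerate}
\item Enlarging $R$ gives a sequence of operations.
\item For an operation $G\to G'$ at $e\notin R$, make the same operation in $\Phi(G,R)$. The result is also reached from $\Phi(G',R)$, by operations at edges composed of $e$ and an edge of $R$.
\item Suppose that the only edges at $w$ are $p:t\to w$ and $q:w\to s$. Then $\Phi(G,R)$ is reached from $\Phi(G/w,R\setminus\{p,q\})$ by the stabilization at $pq$ and an added edge $d'$, followed by the inverse of the row operation at $d'$. By squares, the choice of $d'$ is irrelevant.
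\end{enumerate}
By Lemma \ref{lem:order}, the morphisms (1) are transitive and commute with (2), and the morphisms (2) satisfy all squares at edges outside $R$. The morphisms (3) commute with each other and with changes at other edges.

{\it Step 2. Objects and boundary operations.} Let $G$ be admissible. A {\it path frame} is a set $R$ of paths which is a frame in some expansion, and which leaves room in the following sense. Some infinite path from $t$ has no initial segment in $R$, and some infinite path to $s$ has no final segment in $R$. The expansions in which $R$ is a frame form a directed set, which contains every expansion lying between two of its members. So (2) identifies their thick graphs canonically.

Let a finite set of path frames be a simplex if their union is a path frame. Lemma \ref{lem:sc} applies to this complex. Indeed, in the room left by each of the given simplices we can choose small cylinders, pairwise disjoint. Each cylinder contains incomparable paths to all interior vertices, with room to spare, since the core is irreducible and is not a cycle. Paths from a source to a sink impose no constraint. Hence (1) identifies all these thick graphs canonically, and we obtain an object $\Phi(G)$.

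A path frame of an expansion of $G$ is a path frame of $G$. This defines $\Phi$ on boundary operations, compatibly with their relations and with isomorphisms.

{\it Step 3. Eliminations.} To eliminate $w$, take an expansion with a path frame $R$ having just two edges $p:t\to w$ and $q:w\to s$ at $w$. Make row operations at all other edges entering $w$, and column operations at all other edges leaving $w$. Then apply (3). The result is an expansion of $G/w$ with a path frame. We obtain a morphism $\Phi(G)\to\Phi(G/w)$. By Step 1 and Lemma \ref{lem:order}, it depends neither on the order, nor on the expansion, and it is unchanged when $R$ is enlarged away from $w$.

It remains to compare $p$ with another edge $p'$ such that $R\cup\{p'\}$ is a path frame, and similarly for $q$. We first make the operations common to the two procedures. They leave only $p,p',q$ at $w$. The two morphisms then differ by a loop of changes which involve only the subgraph
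\begin{equation}\label{eq:twin}
t\rightrightarrows w\to s,\qquad\text{or in the second case}\qquad t\to w\rightrightarrows s .
\end{equation}
Suppose these loops are killed. As the complex of Step 2 is connected, the morphism is then independent of all choices. It commutes with isomorphisms and boundary operations.

Now eliminate two vertices $w,w'$, where there is no edge from $w'$ to $w$. Take a frame with edges $p,q$ at $w$ and $p',q'$ at $w'$, and postpone the changes (3) to the end. In either order, Lemma \ref{lem:order} allows us to begin with the row operations at the edges $g\notin R$ entering $\{w,w'\}$ from outside, and the column operations at the edges $f\notin R$ leaving it. Next we make the row operations at the new edges $ge$ and the column operations at the new edges $ef$, where $e\in E(w,w')$. Only $p,q,p',q'$ and the edges $e$ then remain at $w,w'$.

If $w$ is eliminated first, each $e$ is removed by the column operation at $e$ and the row operation at $pe$. If $w'$ is first, it is removed by the row operation at $e$ and the column operation at $eq'$. These procedures commute for different $e$, so we may compare them for one edge at a time, taken last. The two orders therefore differ by loops of changes involving only the subgraph
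\begin{equation}\label{eq:pair}
\{p,\ q,\ p',\ q',\ e\}.
\end{equation}

{\it Step 4. Three relators suffice.} Base a loop of type \eqref{eq:twin} or \eqref{eq:pair} at the graph in which the subgraph has been turned into edges from $t$ to $s$. The loop is a fixed sequence of moves and inverse moves, starting from boundedly many marked edges in $E(t,s)$. It makes sense in any thick graph with enough further edges in $E(t,s)$. No move is made at an edge which can precede or follow a marked edge. By squares, the loop therefore commutes with every move at unmarked edges.

Any two such marked graphs are joined by these moves, their inverses and isomorphisms. Indeed, take a path in the connected complex $\B$. Translate it by row operations with label $(t,s)$, which commute with all moves and enlarge $E(t,s)$. Then realize it at unmarked edges.

So all the loops are conjugate to three elements of a vertex group of $\F'$. They are trivial in $\G$. The quotient $\F''$ of $\F'$ by them has finitely presented vertex groups, by Proposition \ref{prop:fp}. By Proposition \ref{prop:pres}, $\Phi$ is a functor to $\F''$. Its composite with $\F''\to\G$ is isomorphic to the closure functor.
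\end{proof}

\section{Finite presentability}

We will show that $\M(G)$ is assembled from subgroups to which Proposition \ref{prop:factor} applies. Write $G\sim G'$ if $G,G'$ have the same core, and $M_{G'}$ arises from $M_G$ by adding integer multiples of interior rows to source rows and of interior columns to sink columns.

\begin{lemma}\label{lem:sim}
Admissible graphs with $G\sim G'$ are flow equivalent.
\end{lemma}
\begin{proof}
An elimination takes a Schur complement at an entry $-1$, and so induces a bijection on $\sim$-classes. By Franks' theorem \cite{Fr} and Proposition \ref{prop:pres}, we may assume that the matrix of the core is strictly positive. After one operation at each source and sink, all boundary operations are available and remain so. Hence $G,G'$ have expansions with equal matrices.
\end{proof}

Start from a graph flow equivalent to $G$. Adjoin to its matrix zero rows for new sources $t_1,\dots,t_k$, and zero columns for new sinks $s_1,\dots,s_k$. Then add interior rows and columns to these so as to obtain an admissible graph $G^{(k)}$. By Lemma \ref{lem:sim} and its proof, $G^{(k)}$ is unique up to flow equivalence.

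Let $\Theta$ be the graph $\alpha\to v\to\beta$ with two loops at $v$. Form $\Theta^{(1)}$ by adding row $v$ and column $v$ once. As \eqref{eq:block} has determinant $1$, Franks' theorem shows that the core of the closure of $\Theta^{(1)}$ is flow equivalent to the full $2$-shift. For a unimodular core, the $\sim$-class is determined by the Schur complement of the core. This number is the same for the two graphs. So we can fix a flow equivalence
\begin{equation}\label{eq:theta}
\overline{\Theta^{(1)}}\longrightarrow\Theta .
\end{equation}
Suppose that $k$ distinct vertices of $G$ each have two chosen loops. At each of them, lead all other incoming edges through a new vertex $\alpha$ and all other outgoing edges through a new vertex $\beta$. This exhibits $k$ copies of $\Theta$. Replacing them by $\Theta^{(1)}$ gives a graph $G^{(k)}$. Closing all its pairs $(s_i,t_i)$ and applying \eqref{eq:theta} gives a flow equivalence $\overline{G^{(k)}}\to G$. Likewise, closing just one pair gives a graph flow equivalent to $G^{(k-1)}$.

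For $k=0,1,2$, let $\Delta_k(G)$ be the set of flow equivalences $\overline{G^{(k+1)}}\to G$, modulo $\M(G^{(k+1)})$. Closing one pair defines face maps. We obtain a $2$-complex $\Delta(G)$ with ordered simplices. The group $\M(G)$ acts transitively on its $k$-simplices, and a stabilizer is the image of $\M(G^{(k+1)})$.

A general graph has no loops, so we replace loops by closed paths. A {\it site} at an interior vertex $v$ is a non-overlapping ordered pair $a,b$ of closed paths at $v$. Its {\it junctions} in a path are the middle points of the occurrences of $aa,ab,ba,bb$. Two sites are {\it separated} if no occurrence of these four words of either site touches a junction of the other.

Given $k+1$ pairwise separated sites, cut all maximal paths at their junctions. The pieces are described by finitely many forbidden words and conditions at the ends, so they are the maximal paths of a finite graph. Any matching pieces can be joined without creating further junctions. Identify the source and sink belonging to each site, and eliminate transient vertices. We obtain a graph flow equivalent to $G$, in which each site is a pair of loops at its own vertex. Two choices of the graph of pieces differ by a flow equivalence. So the ordered sites determine an element of $\Delta_k(G)$, compatibly with faces.

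For a nonempty set $J$ of interior vertices, define a complex $\mathcal S_J(G)$ as follows. Its simplices are the finite sets of pairwise separated sites at vertices of $J$ to which one more such site can be added.

\begin{lemma}\label{lem:sites}
The complex of ordered simplices of $\mathcal S_J(G)$ is nonempty and simply connected.
\end{lemma}
\begin{proof}
Let $(c_i,d_i)$ be a site which can be added to $\sigma_i$. Choose $p_i\ge1$ so that the closed paths $\gamma_i=d_ic_i^{p_i}$ define distinct periodic orbits, and choose $m>p_i+1$. The paths
\[
c_i^m\gamma_i^{\,n}d_i^m,\qquad c_i^m\gamma_i^{\,n+1}d_i^m
\]
form a site $x_i$, which is separated from $\sigma_i$. Products of these paths follow $\gamma_i$ apart from interruptions of fixed length. So for $i\ne j$ the common subpaths of such products have length bounded independently of $n$. Hence the $x_i$ are pairwise separated for large $n$. Constructing two such sites for each $i$ supplies the additional site required of a simplex. Lemma \ref{lem:sc} applies. Starting the construction from two first return paths at a vertex of $J$ shows that the complex is nonempty.
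\end{proof}

\begin{theorem}\label{thm:main}
The group $\M(G)$ is finitely presented for every admissible graph $G$. In particular $\M_A$ and $\mathcal N_A$ are finitely presented.
\end{theorem}
\begin{proof}
We use graphs with at least three interior vertices. Let $\mathcal S(G)$ be the complex of Lemma \ref{lem:sites} with $J$ the set of all interior vertices. Its $2$-skeleton is simply connected and maps to $\Delta(G)$, so it can serve as a base point. Let $\tilde\G$ be the groupoid whose morphisms are the flow equivalences $g:G\to G'$, each together with a homotopy class of paths in $\Delta(G')$ from $g\mathcal S(G)$ to $\mathcal S(G')$.

An elimination or a boundary operation erases cuts at a single vertex. The sites at the other vertices, and their junctions, are unchanged. They form a connected subcomplex common to $\mathcal S(G)$ and $\mathcal S(G')$. This lifts each generator of Proposition \ref{prop:pres} to $\tilde\G$. A relation involves at most two vertices, and a site at a third vertex shows that it holds for the lifts. Thus $\tilde\G\to\G$ has a section.

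So $\M(G)$ is a retract of the vertex group $E$ of $\tilde\G$. The section also shows that $\Delta(G)$ is connected, and $E$ is the group of all lifts of elements of $\M(G)$ to its universal cover. It acts there with one orbit of cells in each dimension. By \cite{B1}, $E$ is generated by a vertex stabilizer and one element $\tau$. Besides the relations of this stabilizer, it has one relation for the triangle, and the relations
\begin{equation}\label{eq:hnn}
\tau\,\partial_0(x)\,\tau^{-1}=\partial_1(x),\qquad x\in\M(G^{(2)}),
\end{equation}
where $\partial_0,\partial_1$ come from the two ends of an edge.

A flow equivalence of $G^{(1)}$ is determined by its closure, so the vertex stabilizer is $\M(G^{(1)})$. By Proposition \ref{prop:factor}, its inclusion in $\M(G)$ factors through a finitely presented group $P$. Substitute $P$ for the stabilizer in the presentation of $E$. We obtain a group $E'$ through which $E\to\M(G)$ factors. So $\M(G)$ is a retract of $E'$.

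The group $E'$ is finitely generated. Hence $\M(G)$ is finitely generated for every admissible $G$. This applies to $G^{(2)}$, so that finitely many of the relations \eqref{eq:hnn} suffice. Therefore $E'$ is finitely presented, and so is its retract $\M(G)$. The assertion on $\mathcal N_A$ follows from Proposition \ref{prop:onesided}.
\end{proof}

\begin{corollary}\label{cor:main}
The groups $\Aut(\Gamma_A)$ and $\Out(\Gamma_A)$ and the Weyl group of $\mathcal O_A$ are finitely presented. So are $\Aut(V_{n,r})$ and $\Out(V_{n,r})$ for all $n\ge2$ and $r\ge1$.
\end{corollary}
\begin{proof}
By \cite{Ma1}, $\mathcal N_A$ is the normalizer of $\Gamma_A$ in the homeomorphism group of $X_A$, and is isomorphic to the Weyl group. Every automorphism of $\Gamma_A$ is implemented by a unique homeomorphism (\cite{Ma2}, \cite{Mt}). Hence $\Aut(\Gamma_A)\cong\mathcal N_A$. The normal subgroup $\Gamma_A$ is finitely generated \cite{Mt}, so the quotient $\Out(\Gamma_A)$ is finitely presented. Each $V_{n,r}$ is of the form $\Gamma_A$ \cite{Mt}.
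\end{proof}

\end{document}
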